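# Sublinear-Time Distributed MST with Almost Linear Messages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in the CONGEST-KT₁ model a minimum spanning tree (MST) of an $n$-vertex network of diameter $D$ can be computed with $n^{1+o(1)}$ messages in $n^{o(1)}\sqrt{nD}$ rounds. It can also be computed in the near-optimal $\tilde O(D+\sqrt n)$ rounds with $n^{1+o(1)}\min\{D,\sqrt n\}$ messages. For $D=n^{o(1)}$, time and messages are thus simultaneously optimal up to $n^{o(1)}$ factors. The best previous round-optimal algorithm used $\tilde O(n^{4/3})$ messages. The results follow from a spanner construction that improves the main theorem of Izumi, Kitamura and Masuzawa (2026).

## 1. Introduction

The network is a connected simple graph $G$ with $n$ vertices, $m$ edges and hop diameter $D$. In each synchronous round, a vertex may send an $O(\log n)$-bit message over each incident edge. Initially it knows $n$, its own $O(\log n)$-bit identifier and those of its neighbors. Randomness is private. MST weights are polynomially bounded, and all distances are unweighted. An $(\alpha,\beta)$-spanner is a spanning subgraph $H$ with $d_H(u,v)\le \alpha\, d_G(u,v)+\beta$ for all $u,v$.

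### Previous results

MST requires $\Omega(n)$ messages and $\tilde\Omega(D+\sqrt n)$ rounds, the latter already for logarithmic diameter [2]. The best known upper bounds are as follows.

- King, Kutten and Thorup [10] use $\tilde O(n)$ messages and $\tilde O(n)$ rounds.
- Ghaffari and Kuhn [4] and Gmyr and Pandurangan [5] use $\tilde O(n^{3/2})$ messages and $\tilde O(D+\sqrt n)$ rounds. More generally, $\tilde O(n^{1+\kappa})$ messages suffice for broadcast in $\tilde O(D+n^{1-\kappa})$ rounds, and the same holds for MST if $\kappa\le 1/2$ [5].
- The gossip algorithm of Dufoulon, Moses and Pandurangan [3] is also round-optimal, with message bound $\tilde O(n(D+\sqrt n))$.
- For $0\le\lambda\le\kappa\le1/2$, Izumi, Kitamura and Masuzawa [9] construct an $(\alpha,\beta)$-spanner with
$$\alpha=\tilde O(n^\lambda),\qquad \beta=\tilde O(n^{1-\kappa-\lambda}+n^{1-2\kappa+\lambda}).\tag{1}$$
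With probability $1-o(1)$, they use $\tilde O(\min\{m,n^{1+\kappa}\})$ messages and $\tilde O(\alpha+\beta+n^\kappa)$ rounds. This gives round-optimal MST with $\tilde O(n^{4/3})$ messages for $D\le n^{1/3}$.

With $n^{1+o(1)}$ messages, none of these bounds is better than $n^{1-o(1)}$ rounds, even for small $D$.

### New results

**Theorem 1.** Let $1\le k\le n$ and $1\le h\le\log_2 n$ be integers. For some $\Gamma=(\log n)^{O(h)}$, a randomized CONGEST-KT₁ algorithm constructs a spanning subgraph $H$ in at most $\Gamma\,(n/k)^{1/2+1/(2h)}$ rounds. It sends
$$\tilde O\big(nk+n(n/k)^{1/h}\big)$$
messages in expectation and $\tilde O(m)$ messages always. The number of edges of $H$ is at most the number of messages. With high probability, all vertices $u,v$ satisfy
$$d_H(u,v)\le d+\Gamma\min\big\{\sqrt{nd/k},\ n/k\big\},\qquad\text{where } d=d_G(u,v).$$

In the corollaries, correctness and round bounds hold with high probability. Message bounds hold with probability $1-o(1)$, as in [9]. The $n^{o(1)}$ factors are $2^{O(\sqrt{\log n\log\log n})}$.

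**Corollary 2.** Fix $\kappa\in(0,1]$ and $\varepsilon>0$. With $\tilde O(\min\{m,n^{1+\kappa}\})$ messages and $\tilde O(n^{(1-\kappa)/2+\varepsilon})$ rounds, one can construct a single subgraph that is a $(1+\eta,\ \tilde O(n^{1-\kappa}/\eta))$-spanner for every $\eta>0$.

Taking $\eta=n^\lambda$ removes the term $n^{1-2\kappa+\lambda}$ from (1), along with the restrictions $\lambda\le\kappa\le 1/2$. For small $\varepsilon$, the construction is also polynomially faster, since the round bound of [9] is at least $n^{\max\{1-3\kappa/2,\ \kappa\}}$.

**Corollary 3.**

(a) For every $1\le k\le n$, broadcast, leader election and spanning tree can be solved with $k\,n^{1+o(1)}$ messages in $O(D)+n^{o(1)}\sqrt{nD/k}$ rounds. MST can be solved with the same message bound in $\tilde O(D+\sqrt n)+n^{o(1)}\sqrt{nD/k}$ rounds.

(b) For fixed $\kappa\in(0,1]$, MST can be solved with $\tilde O(\min\{m,n^{1+\kappa}\})$ messages in $\tilde O(D+\sqrt n+\sqrt{n^{1-\kappa}D})$ rounds.

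(c) Without knowledge of $D$, MST can be solved in $\tilde O(D+\sqrt n)$ rounds with $n^{1+o(1)}\min\{D,\sqrt n\}$ messages.

The table compares the bounds for $D=n^\delta$, omitting $n^{o(1)}$ factors.

| Quantity | Previous | New |
|---|---|---|
| MST rounds with $n^{1+o(1)}$ messages | $n$ | $n^{(1+\delta)/2}$ |
| Messages for round-optimal MST, $\delta<1/3$ | $n^{4/3}$ | $n^{1+\delta}$ |
| MST rounds × messages, $\delta\le1/3$ | $n^{11/6}$ | $n^{(3+\delta)/2}$ |
| MST rounds × messages, $1/3<\delta<1$ | $n^{(7+\delta)/4}$ | $n^{(3+\delta)/2}$ |

We prove no new lower bound. For $\delta\ge1/3$, our message exponent for round-optimal MST only matches the known one. Simultaneous optimality for all $D$ remains open.

### The idea

The algorithm of [9] samples edges and applies the decomposition of Miller, Peng and Xu [12]. It then finds the edges leaving a cluster by communicating directly at the cluster's boundary and using a linear sketch [1, 10] for its interior. It does this once, and tries to find *all* outgoing edges.

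We find only a *random sample* of the outgoing edges, and we do so recursively. A cluster chooses a hash function that defines the sample. Its subclusters near the boundary recursively find their own sampled outgoing edges, and a sketch recovers the remaining ones.

At each level the cluster radius grows by a factor of about $x$, and a subcluster is near the boundary with probability at most $1/x$. This helps twice. The affordable sampling rate grows by a factor $x$, and only a $1/x$ fraction of the subclusters constrain that rate. As a result, the number of edges without a short detour falls by a factor of about $x^2$ per level. In the end only about $n/(ks^2)$ edges have stretch above $s$. Summing along a shortest path gives Theorem 1.

## 2. Preliminaries

We assume $n$ exceeds an absolute constant, since otherwise we can take $H=G$. Put $L=\lfloor\log_2n\rfloor+1$, so $2^L>n$. For a vertex set $X$, let $\partial X$ be the set of edges of $G$ with exactly one endpoint in $X$. Let $\operatorname{vol}(X)$ and $\Delta(X)$ be the sum and the maximum of the $G$-degrees in $X$.

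The *name* $z_e$ of an edge is the sorted pair of its endpoint identifiers, so both endpoints know it. We regard names as distinct nonzero elements of $\mathbb F=\mathrm{GF}(2^b)$, where $2L\le b=O(\log n)$.

**Sampling.** A *rate* is a number $q=2^{-s}$ with $s\in\{0,\dots,2L\}$. A *sample of rate $q$* is obtained by choosing a uniformly random polynomial $g$ over $\mathbb F$ of degree less than $2L$ and setting
$$S=\{e:\text{the first } s \text{ bits of } g(z_e)\text{ are zero}\}.$$
The events $e\in S$ have probability $q$ and are $2L$-wise independent. The polynomial fits in $O(L)$ messages.

**Lemma 4.** Let $A$ be a fixed edge set and $a$ a positive integer.

1. If $q|A|\le a$, then $\Pr[\,|S\cap A|>2a+2L\,]\le n^{-2}$.
2. If $q|A|\ge1$, then $\Pr[S\cap A\neq\emptyset]\ge1/2$.

*Proof.* Let $N=|S\cap A|$, $\mu=q|A|$ and $t=2L$. For (1), we have $\mathbb E\binom Nt\le a^t/t!$ and $\binom{2a+t}{t}\ge(2a)^t/t!$. Markov's inequality gives the bound $2^{-t}\le n^{-2}$. For (2), $\Pr[N>0]\ge\mu^2/\mathbb E N^2\ge\mu^2/(\mu+\mu^2)\ge 1/2$. ∎

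**Sparse recovery.** We use standard syndrome sketches, as in [8]. For $U\subseteq\mathbb F\setminus\{0\}$, define
$$\sigma_f(U)=\sum_{z\in U}(z,z^2,\dots,z^{2f}).$$
Any $2f$ of these vectors, for distinct nonzero $z$, are linearly independent by the Vandermonde determinant. Hence $\sigma_f$ is injective on sets of size at most $f$. We apply $\sigma_f$ to edge sets through their names.

## 3. One run of the algorithm

A *run* has parameters $k,h$ and an integer $1\le x\le n$. Within a run, $H$ denotes the graph of **all edges over which a message has been sent so far in that run**. Each vertex knows its incident edges in $H$.

The run builds successively coarser partitions $\mathcal P_0,\dots,\mathcal P_h$ of the vertices. Members of $\mathcal P_i$ are *level-$i$ clusters*. The *children* of a level-$(i+1)$ cluster are the level-$i$ clusters it contains.

Each cluster has a rooted spanning tree in $H$ and is named after its root. Its vertices know its name, size and volume, and their own parent, children and depth in the tree. This takes a constant number of broadcasts and convergecasts when the cluster is created.

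After building $\mathcal P_0$, the run executes
$$\text{Explore}(0),\ \text{Merge}(0),\ \text{Explore}(1),\ \dots,\ \text{Merge}(h-1),\ \text{Explore}(h).$$
Each step has a fixed time slot, whose length is given by the worst-case bounds below.

### 3.1 The initial partition

The following is a variant of the degree-adaptive clustering of [9].

**Lemma 5.** One can build $\mathcal P_0$, with trees of depth at most $L$, in $O(L)$ rounds. This uses $O(nL)$ messages in expectation and $O(m)$ always. For an absolute constant $C_0\ge 1$, with probability at least $0.9$,
$$\sum_{X\in\mathcal P_0}\Delta(X)\le C_0nL^2.\tag{2}$$

*Proof.* Let $c=16L$. Each vertex $v$ draws $\rho(v)$ uniformly from $\{1,\dots,n\}$ and is a *root* if $\rho(v)\deg(v)\le cn$. Roots send their value to all neighbors, at an expected cost of at most $c$ messages per vertex.

Each non-root $v$ draws $2L$ independent uniform neighbors and asks them for their degrees. If one has degree at least $2\deg(v)$, then $v$ takes it as its parent. Otherwise $v$ takes the neighboring root with the least $\rho$. If there is none, $v$ starts its own cluster. Every parent pointer at least doubles the degree or ends at a root, so the pointers form trees of depth at most $L$.

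Vertices of degree at most $c$ are always roots. Fix $v$ with $\deg(v)>c$.

- If at least half its neighbors have degree at least $2\deg(v)$, its draws miss all of those with probability at most $2^{-2L}$.
- Otherwise, at least half its neighbors $u$ have $\deg(u)<2\deg(v)$. Each independently satisfies $\rho(u)\le cn/(2\deg v)$ with probability at least $c/(4\deg v)$, and is then a root. None does so with probability at most $e^{-c/8}\le n^{-2}$.

So with probability at least $1-1/n$, every non-root $v$ has either a parent of larger degree or a root parent $u$ with $\deg(v)\le cn/\rho(u)$. By induction down the tree, all vertices in the cluster of a root $u$ then have degree at most $cn/\rho(u)$. In this case the left side of (2) is at most $\sum_{u\in V(G)} cn/\rho(u)$. This sum has expectation $O(nL^2)$, and Markov's inequality finishes the proof. ∎

### 3.2 Merge(i)

Let $Q$ be the graph on $\mathcal P_i$ in which two clusters are adjacent if an edge of $H$ joins them. Merge uses only edges already in $H$, so $Q$ stays fixed.

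We apply the random-shift decomposition of [12] to $Q$. Set
$$p=\frac1{2x(4L+1)},\qquad R=\frac{3L}{p}=O(xL^2).$$
Each $C\in\mathcal P_i$ independently draws an integer $\delta_C\ge0$ with $\Pr[\delta_C\ge s]=(1-p)^s$, and truncates it at $R$. The *center* of $X\in\mathcal P_i$ is the cluster $C$ maximizing the score $\delta_C-d_Q(C,X)$, with ties broken by name. Clusters with the same center are united to form a member of $\mathcal P_{i+1}$.

Call $X\in\mathcal P_i$ **exposed** if some cluster within $Q$-distance $2L$ of $X$ has a different center.

**Lemma 6.** Conditioned on any history before Merge$(i)$, each $X\in\mathcal P_i$ is exposed with probability at most $1/x$.

*Proof.* Truncation changes some value with probability at most $ne^{-3L}\le n^{-2}$. Consider the untruncated values.

Fix $C$ in the component of $X$, and fix all values except $\delta_C$. Then $C$ is the center of $X$ exactly when $\delta_C\ge s$, for some integer $s\ge0$. If $\delta_C\ge s+4L+1$, its score at $X$ exceeds all others by more than $4L$. In that case $C$ is the center of every cluster within distance $2L$ of $X$.

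By memorylessness, given that $C$ is the center of $X$, this happens with probability $(1-p)^{4L+1}\ge1-1/(2x)$. Averaging over $C$ and accounting for truncation, $X$ is exposed with probability at most $1/(2x)+n^{-2}\le1/x$. ∎

**Implementation.** The wave of cluster $C$ starts at step $R-\delta_C$ and advances one edge of $Q$ per step. Each cluster adopts the first wave that reaches it, its own included, with ties broken by name. It forwards only that wave. This computes the centers, because the center $C$ of $X$ is also the center of every cluster on a shortest $C$–$X$ path.

The adoptions form trees of depth at most $R$ in $Q$. The tree of a new cluster consists of its children's trees and one $H$-edge per adoption. By induction, a path in a level-$i$ tree has at most
$$r_i=(2L+1)(2R+1)^i$$
vertices. In particular, $r_h=L^{O(h)}x^h$.

A wave step takes $O(r_i)$ rounds. Each cluster adopts once, using one convergecast, one broadcast and one message per incident $H$-edge. A cluster is exposed exactly when it is within distance $2L-1$ of an endpoint of a $Q$-edge whose ends have different centers. Thus $O(L)$ further flooding steps tell each vertex whether its cluster is exposed. In total, Merge$(i)$ takes $O(r_{i+1})$ rounds and $O(L(n+|E(H)|))$ messages.

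### 3.3 Explore(i)

Define the **awake** clusters from the top down. All level-$i$ clusters are awake, and a child of an awake cluster is awake if it is exposed. No other cluster is awake. Each vertex knows which of its clusters are awake.

A vertex *probes* an incident edge by asking the other endpoint for the names of its clusters at levels $0,\dots,i$. This costs $O(h)$ messages and rounds, and puts the edge in $H$.

Define the capacities
$$f_0=2kx^i+2L,\qquad f_j=2x^{i-j+2}+2L\quad(1\le j\le i).$$

A **trial of rate $q$** is executed by all $X\in\mathcal P_i$ in parallel. The root of $X$ chooses a fresh sample $S$ of rate $q$ and broadcasts its polynomial in $X$. All clusters inside $X$ use this same $S$. Steps $0,1,\dots,i$ then follow in order.

**Step 0.** Each vertex of an awake level-0 cluster probes all its incident $S$-edges, provided there are at most $f_0$ of them.

**Step $j\ge1$.** Each awake level-$j$ cluster $Y$ acts as follows. If $\operatorname{vol}(Y)\le f_j|Y|$, its vertices probe all their incident edges. Otherwise:

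1. Each $v\in Y$ forms the set $E_v$ of its incident $S$-edges, omitting those that it has probed in this trial and that leave $Y$.
2. The cluster computes $\sum_{v\in Y}\sigma_{f_j}(E_v)$ by pipelined convergecast.
3. If this sum equals $\sigma_{f_j}(U)$ for a set $U$ of size at most $f_j$, the root broadcasts $U$. Each vertex of $Y$ probes its incident edges named in $U$.

Decoding may fail or return a wrong set. We do not need to detect this, since only real edges are ever probed and the cost bounds hold regardless.

Explore$(i)$ consists of $L$ **epochs**. Each epoch performs $8L$ trials at each of the $2L+1$ rates.

## 4. Analysis of a run

### 4.1 Cost

**Lemma 7.** A run takes $L^{O(h)}x^{h+1}$ rounds. It sends $\tilde O(n(k+x^2))$ messages in expectation and $\tilde O(m)$ always.

*Proof.* Consider a trial in Explore$(i)$. Broadcasting the polynomials costs $O(nL)$ messages. Step 0 costs $O(h\min\{f_0,\deg v\})$ for each vertex $v$ of an awake level-0 cluster. Step $j\ge1$ costs $O(h\min\{f_j|Y|,\operatorname{vol}(Y)\})$ for each awake $Y$. Thus a trial always costs $\tilde O(m)$.

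The level-$j$ cluster of a fixed vertex is awake only if its clusters at levels $j,\dots,i-1$ are all exposed. Applying Lemma 6 successively, this has probability at most $x^{-(i-j)}$. The expected cost of a trial is therefore
$$O\Big(nL+hn\sum_{j=0}^i f_j\,x^{-(i-j)}\Big)=\tilde O\big(n(k+x^2)\big).$$

There are $O(hL^3)$ trials. Edges enter $H$ only during the initial clustering and the trials. Hence $|E(H)|$ obeys the same bounds, and so does the cost of the merges.

Trees at the same level are vertex-disjoint, and $f_j=O(x^{h+1}+L)$ for $j\ge1$. So a trial takes $O(h(r_h+x^{h+1}+L))$ rounds. The round bound follows. ∎

### 4.2 A trial samples the outgoing edges

For a cluster $Y$ of level at least 1, let $Z(Y)$ be the set of edges of $\partial Y$ whose endpoint in $Y$ lies in a child that is **not** exposed. Define the *load* of a cluster by
$$\tau(Y)=\begin{cases}\Delta(Y)/k&\text{at level }0,\\[4pt]
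\max\Big\{\dfrac{|Z(Y)|}{x^2},\ \displaystyle\max_{Y'\text{ exposed child of }Y}\frac{\tau(Y')}{x}\Big\}&\text{at higher levels,}\end{cases}$$
where an empty maximum is 0. Loads are at most $n^2$. They are used only in the analysis.

**Lemma 8.** Condition on the history before an epoch of Explore$(i)$. Fix $X\in\mathcal P_i$ and $A\subseteq\partial X$ with $|A|>2\tau(X)$. With probability at least $1-n^{-3}$, some edge of $A$ is probed in this epoch.

*Proof.* Let $q$ be the largest rate with $q\tau(X)\le1$. It exists because $\tau(X)\le n^2<2^{2L}$. We have $q|A|\ge1$: if $q=1$ this holds because $A$ is nonempty, and otherwise because $2q\tau(X)>1$.

Consider a trial of rate $q$, and let $S$ be the sample chosen by $X$. Call $S$ *good* if:

- every vertex of an awake level-0 cluster in $X$ has at most $f_0$ incident $S$-edges, and
- every awake level-$j$ cluster $Y\subseteq X$ with $j\ge1$ has $|S\cap Z(Y)|\le f_j$.

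By the definition of loads, an awake level-$j$ cluster $Y\subseteq X$ has $\tau(Y)\le x^{i-j}\tau(X)$. Hence $q\deg(v)\le kx^i$ in the first condition and $q|Z(Y)|\le x^{i-j+2}$ in the second. By Lemma 4(1) and a union bound, $S$ is good with probability at least $1-(h+1)/n\ge3/4$.

*Claim.* If $S$ is good, then after Step $j$, for every awake level-$j$ cluster $Y\subseteq X$, each edge of $S\cap\partial Y$ has been probed in this trial by its endpoint in $Y$.

We use induction on $j$. The claim is immediate for $j=0$, and also when $Y$ probes all its edges. Otherwise, let $U$ be the set of edges of $S\cap\partial Y$ not probed by their endpoint in $Y$ in the earlier steps of this trial.

An $S$-edge with both endpoints in $Y$ occurs in exactly two sets $E_v$, and cancels in characteristic 2. The convergecast therefore computes $\sigma_{f_j}(U)$.

Now consider an edge of $S\cap\partial Y$ with an endpoint in an exposed child $Y'$. This child is awake and the edge lies in $\partial Y'$, so by induction it has already been probed from that endpoint. Thus $U\subseteq S\cap Z(Y)$ and $|U|\le f_j$. The root recovers exactly $U$, and these edges are probed. This proves the claim.

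By Lemma 4(2), with probability at least $1/4$ the sample is good and meets $A$. The claim for $Y=X$ then shows that an edge of $A$ is probed. All $8L$ trials of rate $q$ fail with probability at most $(3/4)^{8L}\le n^{-3}$. ∎

### 4.3 Few edges remain long

Call an edge of $G$ **$i$-long** if, at the end of Explore$(i)$, the level-$i$ clusters of its endpoints are at distance more than $2L$ in the cluster graph $Q$. Infinite distance is included. Let $B_i$ be the number of $i$-long edges, and let
$$\Psi_i=\sum_{X\in\mathcal P_i}\tau(X).$$

The next proof adapts the doubling argument from Haeupler's gossip algorithm [6].

**Lemma 9.** With probability at least $1-1/n$, we have $B_i\le2\Psi_i$.

*Proof.* Let $Q_s$ be the cluster graph after $s$ epochs. We define decreasing families $\mathcal A_s$ of clusters, starting from $\mathcal A_0=\mathcal P_i$. For $X\in\mathcal A_s$, let $F_s(X)$ be the set of $G$-edges from $X$ to clusters $Y\in\mathcal A_s$ with $d_{Q_s}(X,Y)>2s$. Put
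$$\mathcal A_{s+1}=\{X\in\mathcal A_s:\ |F_s(X)|>2\tau(X)\}.$$

These sets are determined before epoch $s+1$. By Lemma 8, with probability at least $1-nL\cdot n^{-3}\ge1-1/n$, for all $s<L$ and all $X\in\mathcal A_{s+1}$, an edge of $F_s(X)$ is probed in epoch $s+1$. Assume this holds.

We show by induction that for $X\in\mathcal A_s$, the ball of radius $s$ around $X$ in $Q_s$ contains at least $2^s$ clusters. This is clear for $s=0$. If $X\in\mathcal A_{s+1}$, then $X$ is adjacent in $Q_{s+1}$ to some $Y\in\mathcal A_s$ with $d_{Q_s}(X,Y)>2s$. The radius-$s$ balls around $X$ and $Y$ in $Q_s$ are disjoint. Both lie in the radius-$(s+1)$ ball around $X$ in $Q_{s+1}$, which completes the induction.

Since $2^L>n$, it follows that $\mathcal A_L=\emptyset$. Take an $i$-long edge between clusters $X$ and $Y$, and let $s<L$ be the last index with both in $\mathcal A_s$. Say $X\notin\mathcal A_{s+1}$. Since $d_{Q_s}(X,Y)>2L>2s$, the edge lies in $F_s(X)$, and $|F_s(X)|\le2\tau(X)$. Charge the edge to $X$. Each cluster leaves the families only once, so it is charged at most $2\tau(X)$ times. ∎

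### 4.4 The total load decreases quadratically

Put $W=8\cdot5^hC_0L^2$.

**Proposition 10.** There is $\Lambda=L^{O(h)}$, independent of $x$, with the following property. With probability at least $1/2$, at the end of a run at most $Wn/(kx^{2h})$ edges $uv$ of $G$ have $d_H(u,v)>\Lambda x^h$.

*Proof.* Let $Y\in\mathcal P_{i+1}$. An edge of $Z(Y)$ joins a non-exposed child $X$ of $Y$ to a level-$i$ cluster outside $Y$. All clusters within $Q$-distance $2L$ of $X$ lie in $Y$, so the edge is $i$-long. Each edge lies in at most two of the sets $Z(Y)$. Bounding the maxima in the definition of $\tau$ by sums gives
$$\Psi_{i+1}\le\frac{2B_i}{x^2}+\frac1x\sum_{\substack{X\in\mathcal P_i\\ X\text{ exposed}}}\tau(X).$$
Both $B_i$ and the level-$i$ loads are determined before Merge$(i)$. Lemma 6 therefore yields
$$\mathbb E[\Psi_{i+1}\mid\text{history before Merge}(i)]\le\frac{2B_i+\Psi_i}{x^2}.\tag{3}$$

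Let $\mathcal E_0$ be the event (2), and let $\mathcal E_{i+1}=\mathcal E_i\cap\{B_i\le2\Psi_i\}$. For $i<h$, the event $\mathcal E_{i+1}$ is determined before Merge$(i)$, so (3) gives
$$\mathbb E[\Psi_{i+1}\mathbf 1_{\mathcal E_{i+1}}]\le\frac5{x^2}\,\mathbb E[\Psi_i\mathbf 1_{\mathcal E_i}].$$
On $\mathcal E_0$ we have $\Psi_0\le C_0nL^2/k$. Hence
$$\mathbb E[B_h\mathbf 1_{\mathcal E_{h+1}}]\le2\,\mathbb E[\Psi_h\mathbf 1_{\mathcal E_h}]\le\frac{Wn}{4kx^{2h}}.$$
By Lemmas 5 and 9, $\Pr[\mathcal E_{h+1}]\ge0.9-(h+1)/n\ge3/4$. Markov's inequality now shows that $B_h\le Wn/(kx^{2h})$ with probability at least $1/2$.

If $uv$ is not $h$-long, then $H$ contains a $u$–$v$ path passing through at most $2L+1$ level-$h$ trees. Its length is at most $(2L+1)r_h\le\Lambda x^h$. ∎

## 5. Proof of Theorem 1

**The algorithm.** Let $x^*$ be the least power of two with $(x^*)^{2h}>Wn/k$. Then
$$x^*\le2(Wn/k)^{1/(2h)}=O\big(L\,(n/k)^{1/(2h)}\big),$$
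and in particular $x^*\le n$. For each $x\in\{1,2,4,\dots,x^*\}$, perform $\Theta(\log n)$ independent runs, one after another. Finally, each vertex of degree at most $k$ sends a message over each incident edge. From now on, $H$ denotes the output, which consists of all edges used at any point.

**Cost.** By Lemma 7, the number of rounds is
$$L^{O(h)}(x^*)^{h+1}=L^{O(h)}(n/k)^{1/2+1/(2h)}.$$
The expected number of messages is $\tilde O(n(k+(x^*)^2))=\tilde O(nk+n(n/k)^{1/h})$, and the number is always $\tilde O(m)$.

**Stretch of edges.** With high probability, for each $x$ some run satisfies the conclusion of Proposition 10. Assume this holds. List the values $d_H(u,v)$, over all edges $uv$ of $G$, as $s_1\ge s_2\ge\dots\ge s_m$.

Fix $\ell\in\{1,\dots,m\}$, and take the least power of two $x\ge 1$ with $Wn/(kx^{2h})<\ell$. Then $x\le x^*$. Fewer than $\ell$ edges have stretch above $\Lambda x^h$, so $s_\ell\le\Lambda x^h$. If $x>1$, minimality gives $x^h\le2^h\sqrt{Wn/(k\ell)}$. Thus, with $\Gamma_0=2^h\Lambda\sqrt W=L^{O(h)}$,
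$$s_\ell\le\Gamma_0\max\Big\{1,\sqrt{\frac n{k\ell}}\Big\}\qquad\text{for all }\ell.\tag{4}$$

**Stretch of paths.** Take a shortest $u$–$v$ path in $G$, of length $d$. Let $d'\le d$ be the number of its edges missing from $H$.

Every vertex of $G$ is adjacent to at most three vertices of a shortest path, so the degrees along the path sum to at most $3n$. Both endpoints of a missing edge have degree greater than $k$. Hence $d'\le3n/k$, which also gives $d'\le\sqrt{3nd'/k}$.

Replace each missing edge by a shortest path in $H$. By (4),
$$d_H(u,v)-d\le\sum_{\ell=1}^{d'}s_\ell\le\Gamma_0\Big(d'+2\sqrt{nd'/k}\Big)\le4\Gamma_0\sqrt{nd'/k}.$$
Since $d'\le\min\{d,3n/k\}$, this is at most $7\Gamma_0\min\{\sqrt{nd/k},\,n/k\}$. Choose $\Gamma=L^{O(h)}$ to be at least $7\Gamma_0$ and at least the factor in the round bound. ∎

## 6. Proofs of the corollaries

We use two known results. Suppose that a connected spanning subgraph $H$, with $M$ edges and diameter $D_H$, has been constructed.

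- **(R1)** With high probability, a leader can be elected in $O(D_H)$ rounds with $\tilde O(M)$ messages [11]. Flooding in $H$ then solves broadcast and spanning tree within the same bounds, and gives a constant-factor estimate of $D_H$.
- **(R2)** With high probability, an MST of $G$ can be computed in CONGEST-KT₁ in $\tilde O(D_H+\sqrt n)$ rounds with $\tilde O(M)$ messages. This is [9, Lemma 3.3], based on [4, 5, 7], applied to $H$ as a $(1,D_H)$-spanner.

By Markov's inequality, an expected message bound holds with probability $1-o(1)$ after multiplication by $\log n$.

**Corollary 2.** Apply Theorem 1 with $k=\lceil n^\kappa\rceil$ and a constant $h\ge\max\{1/\kappa,1/\varepsilon\}$. Then $(n/k)^{1/h}\le k$ and $\Gamma$ is polylogarithmic, which gives the stated costs. For every $\eta>0$, the AM–GM inequality gives
$$\Gamma\sqrt{nd/k}\le\eta d+\frac{\Gamma^2n}{4\eta k}.\qquad∎$$

**Corollary 3(a).** Take $h=\lceil\sqrt{\log n/\log\log n}\,\rceil$. Both $\Gamma$ and $n^{1/h}$ are $2^{O(\sqrt{\log n\log\log n})}$. The construction takes $n^{o(1)}\sqrt{n/k}$ rounds and $k\,n^{1+o(1)}$ messages, and $D_H\le D+\Gamma\sqrt{nD/k}$. Apply (R1) and (R2). ∎

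**Corollary 3(b).** Take $k=\lceil n^\kappa\rceil$ and $h=\lceil1/\kappa\rceil$. Since $(n/k)^{1/h}\le k$, the construction takes $\tilde O(\sqrt n)$ rounds and $\tilde O(\min\{m,nk\})$ messages. It gives $D_H\le D+\tilde O(\sqrt{nD/k})$. Apply (R2). ∎

**Corollary 3(c).** Choose $h$ as in (a). Let $K=\lceil\Gamma^2n^{1/h}\rceil=n^{o(1)}$ and $T=\lceil2\sqrt n\rceil$. For the guesses $D'=1,2,4,\dots$, apply Theorem 1 with $k=KD'$. Each construction takes at most $\sqrt n$ rounds.

After each construction, test $H$ as follows.

1. Vertices draw random $O(\log n)$-bit priorities, which are distinct with high probability.
2. For $T$ rounds, each vertex sends the best priority it has seen to its $H$-neighbors, initially and whenever that value changes. It remembers a neighbor that first supplied its current value.
3. A convergecast along these pointers counts, at each originator, the descendants holding its priority.
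4. An originator that counts $n$ vertices announces success down its tree.

The test takes $O(T)$ rounds. It succeeds if $D_H\le T$, and success implies $D_H\le2T$. By a fixed deadline, either all vertices hear of success or none does.

Order the vertices by distance from a fixed vertex. Each change of that vertex's value corresponds to a new record priority in this order, so there are $O(\log n)$ changes in expectation. The test therefore costs $\tilde O(n+|E(H)|)$ messages in expectation.

Stop at the first success, or after the first guess $D'\ge\sqrt n$. Throughout, $k\le 2K\sqrt n\le n$. If we stop because $D'\ge\sqrt n$, Theorem 1 gives $D_H\le D+\Gamma n/k\le D+\sqrt n$. So in either case $D_H=O(D+\sqrt n)$.

If $D\le\sqrt n$ and $D'\ge D$, then $D_H\le D+\Gamma\sqrt{nD/k}\le T$, and the test succeeds. Thus with high probability the last guess is at most $2\min\{D,\sqrt n\}$. The guesses up to that value cost $n^{1+o(1)}\min\{D,\sqrt n\}$ messages and $\tilde O(\sqrt n)$ rounds in total. Applying (R2) to the last subgraph completes the proof. ∎
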